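\documentclass[10pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Sha}{\operatorname{Sha}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bn}{\boldsymbol{\nu}}

\begin{document}
\title[Diagonal quartic equations]{On the solubility of diagonal quartic equations in four and eight variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the K3 surfaces
\[ a_1^2x_1^4+a_2^2x_2^4=a_3^2x_3^4+a_4^2x_4^4, \]
where none of the numbers $a_ia_j$ ($i<j$) and $a_1a_2a_3a_4$ is a square or twice a square. We prove that the Brauer--Manin obstruction is the only obstruction to the existence of a rational point, and that when it vanishes the rational points are dense in the Zariski and Euclidean topologies. For an explicit set of coefficients of density one, the Hasse principle itself holds. We deduce that every diagonal quartic form in eight variables whose coefficients lie in an explicit set of positive density has a Zariski dense set of rational zeros. The proofs use the recent $2$-converse theorem for elliptic curves over $\Q$, and do not assume Schinzel's hypothesis.
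\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Euler found infinitely many non-trivial solutions of $x^4+y^4=z^4+w^4$, and Elkies \cite{Elk} did the same for $x^4+y^4+z^4=w^4$. Bremner and Ulas \cite{BU} studied the equations $a(x^p-y^q)=b(z^r-w^s)$ with even exponents whose reciprocals add up to $1$, and produced dense sets of rational points by means of elliptic fibrations. The exponents $(4,4,4,4)$ proved the least tractable. The general equation of that type is
\begin{equation}\label{general}
ax^4+by^4+cz^4+dw^4=0.
\end{equation}
If $abcd$ is a square, then by Logan, McKinnon and van Luijk \cite{LML} one rational point outside the $48$ lines and the coordinate planes forces the rational points to be dense, in both the Zariski and the Euclidean topology. Further families with infinitely many points are constructed in \cite{BCU}.

All this work starts from a solution that is already known. It is a different problem to decide whether (\ref{general}) has a solution at all. A conjecture of Skorobogatov predicts that the Brauer--Manin obstruction is the only one. Swinnerton-Dyer \cite{SD00} proved this for sufficiently general coefficients with $abcd$ a square, assuming both Schinzel's hypothesis and the finiteness of Tate--Shafarevich groups. Without conjectures, Vaughan \cite{Vau} obtained the Hasse principle for a diagonal quartic equation in twelve or more variables (see the discussion in \cite{BW}). Even with square-root cancellation on the minor arcs, the circle method would require nine.

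The assumption on Tate--Shafarevich groups can now be dispensed with. A recent preprint of OpenAI \cite[Theorem 1.1]{OA} shows that $\Sha(E)$ is finite if $E/\Q$ has a rational point of order $2$ and $2^\infty$-Selmer corank at most $1$. Since the Cassels--Tate pairing is alternating, this has the following consequence \cite[Corollary 1.3]{CTS}, which is the only form in which we use it.

\begin{thm}[\cite{OA}, \cite{CTS}]\label{converse}
Let $E/\Q$ be an elliptic curve with $E(\Q)[2]\ne0$. If $s=\dim\Sel_2(E)-\dim E(\Q)[2]$ is at most $1$, then $\Sha(E)[2]=0$ and $E(\Q)$ has rank $s$.
\end{thm}

From it, Colliot-Th\'el\`ene and Skorobogatov \cite{CTS} obtained the first unconditional Hasse principles for K3 surfaces. They treat certain Kummer surfaces, and certain pencils of curves of genus $1$ whose singular fibres are of type $I_2$ and all lie over rational points of the base. The standard pencils on (\ref{general}) have fibres of type $I_4$, and these never all lie over rational points.

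The aim of this paper is to prove existence theorems for diagonal quartic equations. In Section \ref{sec2} we study
\begin{equation}\label{four}
V:\quad a_1^2x_1^4+a_2^2x_2^4=a_3^2x_3^4+a_4^2x_4^4.
\end{equation}
For general $a_i$ we show that the Brauer--Manin obstruction is the only obstruction to solubility, and that one rational point implies density (Theorem \ref{thmBM}). For almost all $a_i$, local solubility is already sufficient (Theorem \ref{thmHP}). We know of no earlier unconditional theorem of this kind for diagonal quartic surfaces. The strategy is Swinnerton-Dyer's, as developed in \cite{CSS} and \cite{SD00}, with the binary forms of \cite{HSW} and \cite{CTS} in place of polynomials in one variable.

In Section \ref{sec3} we pass to coefficients that satisfy no algebraic relation. We prove that
\begin{equation}\label{eight}
c_1x_1^4+c_2x_2^4+c_3x_3^4+c_4x_4^4=c_5x_5^4+c_6x_6^4+c_7x_7^4+c_8x_8^4
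\end{equation}
has a Zariski dense set of rational solutions whenever the $c_i$ are positive, squarefree, pairwise coprime, and lie in suitable classes modulo $40$, for instance all in the class of $3$ (Theorem \ref{thm8}). The idea is to find, by a first descent, a linear section of (\ref{eight}) of the shape (\ref{four}).

Section \ref{sec4} contains the result on primes that takes the place of Schinzel's hypothesis. In the last section we indicate what remains open.

\section{The equation $a_1^2x_1^4+a_2^2x_2^4=a_3^2x_3^4+a_4^2x_4^4$}\label{sec2}

Let $a_1,\dots,a_4$ be positive integers, and put $A=a_2a_3$, $B=a_1a_3$, $D=a_1a_2a_3a_4$. We assume that
\begin{equation}\label{generic}
\text{none of the numbers $a_ia_j$ $(i<j)$ and $D$ is a square or twice a square.}
\end{equation}
Equivalently, $-1,2,A,B,D$ are independent in $\Q^*/\Q^{*2}$. In this section $S$ denotes a finite set of places containing $\infty$ and the primes dividing $30D$, and $\Z_S$ is the ring of $S$-integers.

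For $t=(m,n)$ put
\[ L_1=m-n,\quad L_2=m+n,\quad L_3=m,\quad L_4=n,\quad L_5=m^2+n^2, \]
\[ u=L_1L_2,\qquad v=2L_3L_4,\qquad w=L_5, \]
so that $u^2+v^2=w^2$. Call $t$ \emph{regular} if $uvw\ne0$. The following is proved in Section~\ref{sec4}.

\begin{prop}\label{primes}
For each $p\in S$ let $t_p\in\Q_p^2$ be regular. There is $t\in\Z_S^2$, arbitrarily close to $t_p$ for finite $p\in S$ and arbitrarily close to $t_\infty$ in direction, such that each $L_k(t)$ is an $S$-unit times a prime $P_k\notin S$, with $P_1,\dots,P_5$ distinct.
\end{prop}

Write $Y_j=a_jx_j^2$. A general point of $V$ lies on exactly one curve of the pencil
\begin{equation}\label{fibre}
\mathcal{C}_t:\quad wY_3=uY_1+vY_2,\qquad wY_4=uY_2-vY_1.
\end{equation}
These equations are equivalent to
\begin{equation}\label{fibre2}
wY_1=uY_3-vY_4,\qquad wY_2=uY_4+vY_3.
\end{equation}
For regular $t$ consider the elliptic curve
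\[ \mathcal{E}_t:\quad y^2=x(x-Dv^2)(x+Du^2). \]
Over a field $F$ we write the elements of $H^1(F,\mathcal{E}_t[2])$ as triples $e=(e_1,e_2,e_3)$ of classes in $F^*/F^{*2}$, taken modulo the diagonal triples $(r,r,r)$. The triple $e$ stands for the $2$-covering on which $x$, $x-Dv^2$, $x+Du^2$ are $e_1e_2$, $e_2e_3$, $e_1e_3$ times squares. The points $(Dv^2,0)$ and $(-Du^2,0)$ give
\[ T_1=(D,1,1),\qquad T_2=(1,-D,1). \]
On $\mathcal{C}_t$ put $x=DuvY_3/Y_4$. By (\ref{fibre2}) we have $x-Dv^2=DvwY_1/Y_4$ and $x+Du^2=DuwY_2/Y_4$. So $\mathcal{C}_t$ is the $2$-covering
\[ \xi=(a_1u,\;a_2v,\;a_3w). \]

Let $W_p(t)$ be the image of $\mathcal{E}_t(\Q_p)$ in $H^1(\Q_p,\mathcal{E}_t[2])$. As a set of triples it is locally constant in $t$, because solubility over $\Q_p$ is an open and closed condition in a smooth proper family. In terms of Hilbert symbols, the local Tate pairing is
\[ \langle e,g\rangle_p=\prod_{i\ne j}(e_i,g_j)_p. \]
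It is trivial on $W_p(t)$, and the product over all places is $1$ for global classes. At an odd prime of good reduction, $W_p(t)$ consists of the unramified classes, that is, those represented by triples of units.

Let $\mathcal{H}_S$ be the group of formal triples
\[ e=(r_1u^\alpha,\;r_2v^\beta,\;r_3w^\gamma),\qquad r_i\in\Z_S^*,\quad \alpha,\beta,\gamma\in\Z/2\Z, \]
modulo squares and diagonal triples. It contains the group $\Sigma_0=\langle T_1,T_2,\xi\rangle$ of order $8$. Let $\sigma(k)=1,1,2,2,3$ for $k=1,\dots,5$; this is the position in which $L_k$ occurs. Modulo $L_k$, the product of the other two entries of $e$ is a square times a constant $\partial_ke$, namely
\begin{gather*}
\partial_1e=2^{\beta+\gamma}r_2r_3,\qquad \partial_2e=(-1)^\beta2^{\beta+\gamma}r_2r_3,\\
\partial_3e=(-1)^\alpha r_1r_3,\qquad \partial_4e=r_1r_3,\qquad \partial_5e=2^\alpha r_1r_2.
\end{gather*}
(For the last formula note that $u=2m^2-w$ and $v=(m+n)^2-w$.) The groups $G_k=\partial_k\Sigma_0\subset\Q^*/\Q^{*2}$ are
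\begin{gather*}
G_1=\langle -D,A\rangle,\qquad G_2=\langle -D,-A\rangle,\\
G_3=\langle D,-B\rangle,\qquad G_4=\langle D,B\rangle,\qquad G_5=\langle -1,D,2AB\rangle.
\end{gather*}

We need two lemmas. The first is the analogue of Condition (D) of \cite{CSS}.

\begin{lem}\label{lemD}
If $e\in\mathcal{H}_S$ and $\partial_ke\in G_k$ for all $k$, then $e\in\Sigma_0$.
\end{lem}
\begin{proof}
Multiplying by $\xi$ if necessary, we may suppose that $\beta=0$. Then $\partial_1e=\partial_2e$ lies in $G_1\cap G_2=\langle-D\rangle$, and using $T_2$ we arrange that $r_2r_3=2^\gamma$. The conditions for $k=3,4$ give $r_1r_3\in B^\alpha\langle D\rangle$, and using $T_1$ we arrange that $r_1r_3=B^\alpha$. Now $\partial_5e=2^{\alpha+\gamma}B^\alpha$ lies in $G_5$. By (\ref{generic}) this forces $\alpha=\gamma=0$, so $e$ is diagonal.
\end{proof}

\begin{lem}\label{lemlocal}
Let $p\notin S$ and let $t\in\Z_p^2$ be regular. Suppose that $p\mid L_k(t)$ for exactly one $k$, and that the elements of $G_k$ are squares modulo $p$. Then $W_p(t)$ consists of the classes of triples that are trivial outside position $\sigma(k)$.

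Consequently, for $e\in\mathcal{H}_S$ we have $e(t)\in W_p(t)$ if and only if $\partial_ke$ is a square modulo $p$. In particular $\mathcal{C}_t(\Q_p)\ne\emptyset$. For $g\in W_p(t)$ we have
\begin{equation}\label{pairing}
\langle e(t),g\rangle_p=\leg{\partial_ke}{p}^{\nu_p(g)},
\end{equation}
where $\nu_p(g)$ is $0$ if $g$ is unramified and $1$ otherwise.
\end{lem}
\begin{proof}
Exactly two of the roots $0$, $Dv^2$, $-Du^2$ are congruent modulo $p$. Call them $\rho',\rho''$, and call the third $\rho$. Up to squares, $\rho'-\rho$ is $-D$ if $k\le2$ and $D$ otherwise, so it is a square.

Let $(x,y)\in\mathcal{E}_t(\Q_p)$ with $y\neq0$. If $x\equiv\rho'\pmod p$, then $x-\rho$ is a square. If not, then $(x-\rho')/(x-\rho'')\equiv1\pmod p$, and again $x-\rho$ is a square. Thus $W_p(t)$ is contained in the stated group, and both have order $4$. The other assertions follow at once.
\end{proof}

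By a \emph{datum} we mean a set $S$ together with a family $\bt=(t_p)_{p\in S}$ of regular points $t_p\in\Q_p^2$ such that $\mathcal{C}_{t_p}(\Q_p)\ne\emptyset$. A datum defines characters
\[ \theta_k(r)=\prod_{p\in S}\bigl(r,L_k(t_p)\bigr)_p\qquad(r\in\Z_S^*). \]
We call it \emph{admissible} if $\theta_k$ is trivial on $G_k$ for every $k$. A \emph{prime point} of $\bt$ is a point $t$ as in Proposition \ref{primes}, so close that for all $p\in S$ we have $W_p(t)=W_p(t_p)$ and $L_k(t)/L_k(t_p)\in\Q_p^{*2}$. For a prime point, Hilbert reciprocity gives
\begin{equation}\label{recip}
\theta_k(r)=\leg{r}{P_k}\qquad(r\in\Z_S^*).
\end{equation}

\begin{thm}\label{thmBM}
Assume {\rm(\ref{generic})}. The following are equivalent.
\begin{enumerate}
\item[(i)] $V$ has a rational point.
\item[(ii)] $V$ has an adelic point orthogonal to $\operatorname{Br}V$.
\item[(iii)] There is an admissible datum.
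\item[(iv)] $V(\Q)$ is Zariski dense in $V$, and dense in $V(\R)$ in the Euclidean topology.
\end{enumerate}
\end{thm}
\begin{proof}
The implications (iv)$\Rightarrow$(i)$\Rightarrow$(ii) are clear.

For (ii)$\Rightarrow$(iii) we use Harari's formal lemma \cite[Corollaire 2.6.1]{Har}. Let $U$ be a dense open subset of a smooth projective variety with non-empty Brauer--Manin set, and let finitely many elements of $\operatorname{Br}U$ be given. The lemma provides an arbitrarily large finite set $S$, and points of $U(\Q_p)$ for $p\in S$, at which the invariants of each given element add up to zero. Now the variety of pairs $(x,t)$ with $t$ regular and $x\in\mathcal{C}_t$ is birational to $V\times\mathbb{P}^1$. Apply the lemma to a common open subset and to the quaternion algebras $(r,L_k)$ with $r\in G_k$. The result is an admissible datum.

It remains to prove (iii)$\Rightarrow$(iv). We shall enlarge the datum until the Selmer group at its prime points is $\Sigma_0$.

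\smallskip
\emph{Step 1: two auxiliary primes.} The field $\Q(\zeta_8,\sqrt{1+i})$ is a non-abelian Galois extension of $\Q$. By Chebotarev's theorem we can therefore choose distinct primes $q_1,q_2\notin S$ with the following properties: every $S$-unit is a square modulo $q_j$; $q_1$ is a square modulo $q_2$; and $1+\iota_j$ is a non-residue modulo $q_j$, where $\iota_j$ is an integer with $\iota_j^2\equiv-1\pmod{q_j}$. Then $\iota_j$ is a residue, and $\iota_j-1\equiv\iota_j(1+\iota_j)$ is a non-residue.

Adjoin $q_1,q_2$ to $S$, with
\[ t_{q_1}=(\iota_1,1),\qquad t_{q_2}=(\eta\iota_2,\eta), \]
where $\eta$ is a non-residue modulo $q_2$. By Lemma \ref{lemlocal} we obtain a datum, and it is still admissible. By quadratic reciprocity, $q_j$ is a square at every other place of the enlarged set $S$. Putting $f_j=(1,1,q_j)$, we deduce that
\begin{equation}\label{prepared}
\begin{gathered}
f_1,f_2\in W_p(t_p)\quad\text{for all }p\in S,\\
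(\theta_k(q_1))_{k\le4}=(-1,-1,1,1),\qquad(\theta_k(q_2))_{k\le4}=(1,1,-1,-1).
\end{gathered}
\end{equation}
Note that $\partial_kf_j=q_j$ for $k\le4$, while $\partial_5f_j=1$. From now on $q_1,q_2$ are fixed. An admissible datum with $q_1,q_2\in S$ that satisfies (\ref{prepared}) will be called \emph{prepared}.

\smallskip
\emph{Step 2: the Selmer group.} For a prepared datum $\bt$ put
\[ \Sigma(\bt)=\{e\in\mathcal{H}_S:\ e(t_p)\in W_p(t_p)\text{ for }p\in S,\ \ \theta_k(\partial_ke)=1\text{ for all }k\}. \]
This finite group contains $\Sigma_0$. We claim that, for any prime point $t$, the map $e\mapsto e(t)$ is an isomorphism $\Sigma(\bt)\to\Sel_2(\mathcal{E}_t)$.

The map is injective on $\mathcal{H}_S$ because the $P_k$ are distinct. By Lemma \ref{lemlocal} and (\ref{recip}), the class $e(t)$ lies in the Selmer group exactly when $e\in\Sigma(\bt)$. Now let $g$ be any Selmer class. In the relation $\prod_p\langle f_j,g\rangle_p=1$ only the primes $P_k$ can contribute. So (\ref{pairing}) and (\ref{prepared}) give
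\[ \nu_{P_1}(g)=\nu_{P_2}(g),\qquad \nu_{P_3}(g)=\nu_{P_4}(g). \]
Hence the quotient of $g$ by a suitable triple $(u^\alpha,v^\beta,w^\gamma)$ is unramified outside $S$, and $g$ comes from $\mathcal{H}_S$. This proves the claim.

\smallskip
\emph{Step 3: reducing the Selmer group.} Suppose that $e\in\Sigma(\bt)\setminus\Sigma_0$. Put $G_k'=\langle G_k,q_1,q_2\rangle$ for $k\le4$, and $G_5'=G_5$. Then $\partial_ke\notin G_k'$ for some $k$. Indeed, in the contrary case the condition for $k=5$ allows us to write $e=e'f$, where $f\in\langle f_1,f_2\rangle$ and the constants of $e'$ are prime to $q_1q_2$. Lemma \ref{lemD} gives $e'\in\Sigma_0$, so that $f\in\Sigma(\bt)$. By (\ref{prepared}) this forces $f=1$, a contradiction.

Fix such a $k$. Choose a prime $p\notin S$ modulo which the elements of $G_k'$ are squares and $\partial_ke$ is not. Choose $t_p\in\Z_p^2$ so that $L_k(t_p)$ has valuation $1$ and the other $L_l(t_p)$ are units. For $k=5$ this is possible because $-1\in G_5$. Adjoining $t_p$ gives a datum $\bt'$, by Lemma \ref{lemlocal}. On $\Z_S^*$ its characters are
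\[ \theta_k'=\theta_k\cdot\leg{\cdot}{p},\qquad \theta_l'=\theta_l\quad(l\ne k). \]
Together with Lemma \ref{lemlocal}, this shows that $\bt'$ is prepared.

Let $t'$ be a prime point of $\bt'$, with primes $P_l'$. The class $e(t')$ satisfies every local condition except at $p$ and $P_k'$, and modulo both of these $\partial_ke$ is a non-residue. Let $g\in\Sigma(\bt')$. Pairing $e(t')$ with $g(t')$ gives
\[ \nu_p(g(t'))=\nu_{P_k'}(g(t')). \]
Since $L_k(t')$ has valuation $1$ at both primes, the constant part of $g$ is unramified at $p$. In other words, $g\in\mathcal{H}_S$. The local condition at $p$ now says that $\partial_kg$ is a square modulo $p$. Hence $g\in\Sigma(\bt)$ and $g\ne e$. Thus $\Sigma(\bt')$ is a proper subgroup of $\Sigma(\bt)$.

\smallskip
\emph{Step 4: conclusion.} After finitely many steps we have $\Sigma(\bt)=\Sigma_0$. At every prime point $t$, the group $\Sel_2(\mathcal{E}_t)$ then has dimension $3$ and contains the class of $\mathcal{C}_t$. By Theorem \ref{converse}, the curve $\mathcal{C}_t$ has a rational point and its Jacobian has rank $1$.

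A small change in $t_\infty$ affects none of this. So infinitely many curves of the pencil have infinitely many rational points, and $V(\Q)$ is Zariski dense. Euclidean density follows from \cite[Theorem 1.1]{LML}, quoted in the introduction.
\end{proof}

Next we show that for most coefficients there is no obstruction.

\begin{thm}\label{thmHP}
Suppose that for $j=1,2,3$ there is a prime $p_j>800$ that divides $a_j$ to an odd power and does not divide any other $a_i$. If $V$ has points over every completion of $\Q$, then $V(\Q)$ is dense in the Zariski and Euclidean topologies.
\end{thm}
\begin{proof}
Each of the seven numbers in (\ref{generic}) has odd valuation at some $p_j$, so (\ref{generic}) holds. Local solubility provides a datum. It defines a character $\theta(g)=\prod_k\theta_k(g_k)$ of the group $G=G_1\times\dots\times G_5$. We must make $\theta$ trivial, and we do so by varying $t_{p_1},t_{p_2},t_{p_3}$.

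Let $p=p_j$. For $t\in\Z_p^2$ with $p\nmid uvw$, put $\lambda_k=\leg{L_k(t)}{p}$. Every vector $\lambda\in\{\pm1\}^5$ occurs. Indeed, by Weil's bound there are at least $(p-25\sqrt p-40)/16>0$ residues $s$ for which $s-1$, $s+1$, $s$, $s^2+1$ have prescribed non-zero quadratic characters, and we may take $t=(ns,n)$.

At the point with $Y_j=0$ on the line (\ref{fibre}), the other three coordinates are proportional to $\pm u,\pm v,\pm w$ in some order. This point lifts to $\mathcal{C}_t(\Q_p)$ as soon as $uv$ and $uw$ have the appropriate quadratic characters. So we may choose $t_p$ with $\lambda$ anywhere in a certain coset of the group $\{\lambda_1\lambda_2=\lambda_3\lambda_4=\lambda_5\}$.

In this way $\theta$ can be multiplied by any character of $G$ that is trivial on the subgroup
\[ G^0=\{g:\ g_1g_2,\ g_3g_4,\ g_1g_3g_5\text{ have even valuation at }p_1,p_2,p_3\}. \]
It is therefore enough to show that $\theta$ is always trivial on $G^0$.

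The defining condition says that the three products lie in $\langle-1,2\rangle$. It holds for $\partial e=(\partial_1e,\dots,\partial_5e)$ when $e\in\Sigma_0$. Multiplying $g\in G^0$ by such an element, we can arrange that $g_1=1$ and $g_4\in\{1,B\}$. Then (\ref{generic}) forces $g=(1,1,1,1,\pm1)$. We have $\theta_5(-1)=1$, because $L_5$ is a sum of two squares. So it remains to prove that $\theta(\partial e)=1$ for $e$ in the coset $\xi\langle T_1,T_2\rangle$, which generates $\Sigma_0$.

This coset consists of
\[ (a_1u,a_2v,a_3w),\quad(a_2u,-a_1v,a_4w),\quad(a_3u,-a_4v,a_1w),\quad(a_4u,a_3v,a_2w). \]
The associated conics $e_1X^2+e_2Y^2=e_3Z^2$ are exactly the four equations (\ref{fibre}) and (\ref{fibre2}). At a prime point $t$, each of these conics is soluble at all places of $S$, since a point of $\mathcal{C}_t$ has at most one zero coordinate. Its Hilbert symbol at $P_k$ is $\leg{\partial_ke}{P_k}$, and it has good reduction elsewhere. Reciprocity and (\ref{recip}) give $\theta(\partial e)=1$.
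\end{proof}

Since $\sum1/p$ diverges, the primes $p_1,p_2,p_3$ exist for a set of quadruples $(a_1,\dots,a_4)$ of density one. In the following case the criterion is completely explicit.

\begin{cor}\label{cor5}
Let $a_1,\dots,a_4>1$ be squarefree and pairwise coprime, with no prime factor below $800$. If
\begin{equation}\label{mod5}
a_1^2\equiv a_2^2\equiv-a_3^2\equiv-a_4^2\pmod5,
\end{equation}
then $V(\Q)$ is empty. Otherwise $V(\Q)$ is Zariski dense.
\end{cor}
\begin{proof}
We check local solubility, which is obvious over $\R$. For $p\ge37$ at least three coefficients are units, and a smooth plane quartic over $\mathbb{F}_p$ has a point by Weil's bound.

Let $p<37$. If $a_i^2/a_k^2$ is a fourth power in $\Q_p$ for some $i\le2<k$, there is a point. Assume that this is not so. Then $p=2$ or $p\equiv1\pmod4$.

For $p=2$ the $a_i^2$ are $1,1,9,9$ or $9,9,1,1$ modulo $16$. So $(a_3^2+a_4^2-a_2^2)/a_1^2$ is $1$ modulo $16$, and is a fourth power.

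For odd $p$, the numbers $a_1a_2$ and $a_3a_4$ are residues and $a_1a_3$ is not. For $p=17$ there is a point with $x_3=x_4=0$. For $p=5,13,29$ the equation is equivalent to $\sum x_i^4=0$. This is soluble for $13=1+3+9$ and for $29=1+1+7+20$, the summands being fourth power residues. It is insoluble for $p=5$, and that case is (\ref{mod5}).
\end{proof}

\section{The equation $c_1x_1^4+\dots+c_4x_4^4=c_5x_5^4+\dots+c_8x_8^4$}\label{sec3}

In this section $c_1,\dots,c_8$ are squarefree, pairwise coprime positive integers, either all congruent to $3$ or all congruent to $7$ modulo $8$. We group the variables in pairs, and make the four binary forms take values in a single square class. Simultaneous twists of this kind were used for cubic surfaces in \cite{SD01} and for Kummer surfaces in \cite{SSD}.

\begin{lem}\label{lemtwist}
There is a squarefree integer $d>0$, prime to $10c_1\cdots c_8$, such that each of the curves
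\[ \mathcal{D}_j:\quad c_{2j-1}x^4+c_{2j}y^4=dz^2\qquad(j=1,\dots,4) \]
has infinitely many rational points.
\end{lem}
\begin{proof}
Choose primes $q_1\equiv3$ and $q_2\equiv7\pmod 8$ modulo which all four products $c_{2j-1}c_{2j}$ are non-residues. For each $j$ choose a tree $\Gamma_j$ whose vertices are the primes dividing $c_{2j-1}c_{2j}$, such that every edge joins a divisor of $c_{2j-1}$ to a divisor of $c_{2j}$. For each edge $e$ of the four trees in turn, choose a new prime $p_e\equiv1\pmod8$ such that:
\begin{itemize}
\item all four ratios $c_{2j-1}/c_{2j}$ are fourth powers modulo $p_e$;
\item among $q_1$, $q_2$, the primes dividing $c_1\cdots c_8$ and the earlier $p_{e'}$, the non-residues modulo $p_e$ are exactly the two ends of $e$.
\end{itemize}
This is possible by Chebotarev's theorem. Indeed, the quadratic subfields of the field generated by $\zeta_8$ and the fourth roots of the four ratios correspond to the group generated by $-1$, $2$ and the $c_{2j-1}c_{2j}$, and the prescribed character is trivial on that group.

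Finally choose a prime $q_3$, by Dirichlet's theorem, so that $d=q_1q_2q_3\prod_ep_e$ satisfies the following conditions, where $(a,b)$ runs through the four pairs $(c_{2j-1},c_{2j})$:
\[ d\equiv c_1 \bmod 8,\qquad\leg{bd}{\ell}=1\ \ (\ell\mid a),\qquad\leg{ad}{\ell}=1\ \ (\ell\mid b),\qquad\leg{d/p_e}{p_e}=-1. \]
Then $q_3\equiv3\pmod4$. Also
\[ \leg{ab}{d}=\leg{d}{ab}=\leg ba\leg ab=-1, \]
so $ab$ is a non-residue modulo $q_3$. Thus $-a/b$ is a fourth power modulo every prime dividing $d$. It follows that each $\mathcal{D}_j$ is everywhere locally soluble.

Fix $j$, and put $M=abd^2$. We use descent by the $2$-isogeny between
\[ E:\ Y^2=X^3+MX\qquad\text{and}\qquad E':\ Y^2=X^3-4MX, \]
as in \cite[Chapter X]{Sil}. For $M^*\in\{M,-4M\}$ let $\mathcal{S}(M^*)$ be the group of squarefree divisors $\delta$ of $M^*$ for which
\[ \delta x^4+(M^*/\delta)y^4=z^2 \]
is everywhere locally soluble. The curve $\mathcal{D}_j$ is the torsor under $E'$ given by $ad\in\mathcal{S}(M)$. We claim that
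\begin{equation}\label{isog}
\mathcal{S}(M)=\langle ab,ad\rangle,\qquad\mathcal{S}(-4M)=\langle-ab\rangle.
\end{equation}

Comparing the valuations of the two terms gives the following necessary conditions on $\delta\in\mathcal{S}(M^*)$.
\begin{enumerate}
\item[(a)] If $\ell\mid ab$ and $\ell\nmid\delta$, then $\delta$ is a square modulo $\ell$.
\item[(b)] Either $\delta$ or $\delta/(ad)$ is a square in $\Q_{p_e}$. (If $p_e\mid\delta$, then $-\delta^2/M^*$ must be a fourth power, and $-1$, $-4$, $a/b$ are fourth powers.)
\item[(c)] If $M^*=M$, then $\delta>0$ and $\delta\equiv1\pmod 8$.
\item[(d)] If $M^*=-4M$, then $\delta$ is a non-zero square modulo $q_1$, $q_2$ and $q_3$.
\end{enumerate}

We may assume that $q_3\nmid\delta$, by (d) or after multiplying by $ad$. If $e$ is not an edge of $\Gamma_j$, then $ad/p_e$ is a non-residue modulo $p_e$, whereas the part of $\delta$ prime to $p_e$ is a residue. So $p_e\nmid\delta$ by (b). If $e$ is an edge of $\Gamma_j$, then $ad/p_e$ is a residue, and (b) shows that $\delta$ is divisible by both ends of $e$ or by neither.

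As $\Gamma_j$ is connected, we may now suppose that $\delta$ is prime to $ab$, after multiplying by the class of $M^*$ if necessary. Thus $\delta=\delta_0\prod_{e\in I}p_e$, where $\delta_0\mid2q_1q_2$ and $I$ is a set of edges of $\Gamma_j$. Either of (c) and (d) gives $\delta_0=1$. By (a), every vertex lies on an even number of edges of $I$. In a tree this forces $I=\emptyset$, and (\ref{isog}) is proved.

Since $E'(\Q)[2]$ has order $2$, we have an exact sequence
\[ 0\to\langle ab\rangle\to\mathcal{S}(M)\to\Sel_2(E')\to\mathcal{S}(-4M). \]
So $\dim\Sel_2(E')\le2$, and Theorem \ref{converse} shows that $\mathcal{D}_j$ has a rational point. All the classes in (\ref{isog}) now come from rational points, so the rank of $E'$ is $2+1-2=1$.
\end{proof}

\begin{lem}\label{lemeven}
Let $T$ be a finite set of primes. Each $\mathcal{D}_j$ has infinitely many points with $x,y$ coprime integers for which $z$ is a positive integer, is not a square, and has even valuation at every prime of $T$.
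\end{lem}
\begin{proof}
Keep the notation of the last proof. For coprime $x,y$ the number $z$ is an integer. It is prime to $2ab$, because $a,b$ are squarefree and coprime and $a+b\equiv2\pmod4$. So we may assume that no prime of $T$ divides $2ab$.

The $2$-covering map $\psi:\mathcal{D}_j\to E'$ is given by $X=-4ab(xy/z)^2$. For $p\in T$ and a point $R\ne O$ of $E'(\Q)$, put $h_p(R)=\max\{0,-v_p(X(R))/2\}$. Then $v_p(z)=h_p(\psi(x,y,z))$. If $h_p(R)>0$, the formal group gives $h_p(nR)=h_p(R)+v_p(n)$.

The set $\psi(\mathcal{D}_j(\Q))$ is a coset of $2E'(\Q)$, so it contains all odd multiples of some point $R$ of infinite order. Replace $R$ by an odd multiple for which the set of $p\in T$ with $h_p(R)>0$ is as large as possible. Then multiply $R$ by the product of those $p\in T$ for which $h_p(R)$ is odd. Now $h_p(nR)$ is even for all $p\in T$ and all odd $n$ with no prime factor in $T$.

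Finally, $z$ is a square for only finitely many of these points, by Faltings' theorem for the curve $ax^4+by^4=dz^4$.
\end{proof}

\begin{thm}\label{thm8}
Let $c_1,\dots,c_8$ be squarefree, pairwise coprime positive integers, all congruent to $3$ or all congruent to $7$ modulo $8$. Suppose that $c_1\equiv c_2\equiv c_5\equiv c_6\pmod5$. Then the rational points are Zariski dense on the hypersurface
\[ c_1x_1^4+c_2x_2^4+c_3x_3^4+c_4x_4^4=c_5x_5^4+c_6x_6^4+c_7x_7^4+c_8x_8^4. \]
\end{thm}
\begin{proof}
For $j=1,\dots,4$ in turn, choose a point $(\alpha_j,\beta_j,z_j)$ on $\mathcal{D}_j$ by Lemma \ref{lemeven}, and write $z_j=a_jy_j^2$ with $a_j>1$ squarefree. At the $j$th step take $T$ to consist of the primes below $800$ and the primes dividing $a_1\cdots a_{j-1}$. The substitution
\[ (x_{2j-1},x_{2j})=(\alpha_j,\beta_j)\,X_j/y_j \]
turns the equation into
\[ d\,(a_1^2X_1^4+a_2^2X_2^4-a_3^2X_3^4-a_4^2X_4^4)=0, \]
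and the $a_j$ satisfy the hypotheses of Corollary \ref{cor5}.

By coprimality, $5\nmid c_1$. Each of $dz_1^2$ and $dz_3^2$ is congruent to $c_1$ or $2c_1$ modulo $5$, and they have the same quadratic character, so they are congruent. Hence $a_1^2\equiv a_3^2\pmod 5$, and (\ref{mod5}) fails. The rational points are therefore Zariski dense on this surface.

The surface is a fibre of the projection $x\mapsto((x_{2j-1}:x_{2j}))_j$ to $(\mathbb{P}^1)^4$. There were infinitely many choices at each step, so the fibres obtained lie over a Zariski dense subset of $(\mathbb{P}^1)^4$.
\end{proof}

\section{Prime values of $m$, $n$, $m\pm n$ and $m^2+n^2$}\label{sec4}

In this section we prove Proposition \ref{primes}. The method is that of Green and Sawhney \cite{GS}, who treated two linear forms together with a quadratic form. Further linear forms are the subject of recent work of Achenjang and Woo \cite{AW}. We claim no novelty here, and include the argument in order to have the exact statement that we used.

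Let $N$ be large, and let $K$ denote an arbitrarily large constant. Put
\[ Q=\exp((\log N)^{1/10}),\qquad\Lambda^\sharp(x)=\prod_{p<Q}(1-1/p)^{-1}1_{p\nmid x}. \]
Let $\Lambda'(x)$ be $\log x$ if $x$ is prime and $0$ otherwise. We quote two results. The first is Leng's estimate for Gowers norms \cite[Theorem 6]{Len}, which rests on \cite{LSS}. Prime powers being negligible, it says that for every $s$,
\begin{equation}\label{leng}
\|\Lambda'-\Lambda^\sharp\|_{U^s[N]}\ll_{s,K}(\log N)^{-K}.
\end{equation}
The second is Kai's form \cite{Kai} of Mitsui's theorem. Let $\Omega$ be a convex open subset of the disc $|z|<N$, and let $\mathfrak q\subset\Z[i]$ be an ideal of norm at most $\exp(c\sqrt{\log N})$. The Gaussian primes $\varpi\in\Omega$ in any reduced class modulo $\mathfrak q$ satisfy
\begin{equation}\label{mitsui}
\sum_\varpi\log|\varpi|^2=\frac{4\operatorname{area}(\Omega)}{\pi\varphi(\mathfrak q)}+O\Bigl(\frac{N^{2\beta}}{\varphi(\mathfrak q)}\Bigr)+O\bigl(N^2e^{-c\sqrt{\log N}}\bigr).
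\end{equation}
Here $c>0$ is absolute, and the middle term occurs only if a real Hecke character modulo $\mathfrak q$ has an exceptional zero $\beta$.

We begin with a concatenation lemma of the type due to Kuca and to Kravitz, Kuca and Leng \cite{KKL}. Let $G$ be a finite abelian group. For $f:G\to[-1,1]$ write $\Delta_hf(x)=f(x)f(x+h)$. For probability measures $\mu_1,\dots,\mu_s$ on $G$ put
\[ [f;\mu_1,\dots,\mu_s]=\E_{x\in G}\,\E\,\Delta_{h_1'-h_1}\cdots\Delta_{h_s'-h_s}f(x), \]
where the $h_r,h_r'$ are independent, with law $\mu_r$. This number lies in $[0,1]$ and is symmetric in the measures. It equals $\|f\|_{U^s}^{2^s}$ if they are all the uniform measure $\mathbf u$. By $s$ applications of the Cauchy--Schwarz inequality,
\begin{equation}\label{box}
\E_x\sup_{g_1,\dots,g_s}\Bigl|\E_h\,f(x+h_1+\dots+h_s)\prod_rg_r(h)\Bigr|^{2^s}\le[f;\mu_1,\dots,\mu_s],
\end{equation}
where $|g_r|\le1$ and $g_r$ does not depend on $h_r$.

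\begin{lem}\label{concat}
Let $s\ge1$, and let $T$ be a power of $2$. There are $k$ and $0<c\le1$, depending only on $s$ and $T$, with the following property. Suppose that $\mu_{1,i},\dots,\mu_{s,i}$ depend on a random index $i$, and that
\[ \sum_{\chi\in\widehat G}\bigl(\E_i|\widehat\mu_{r,i}(\chi)|^2\bigr)^T\le C\qquad(r=1,\dots,s). \]
Then $\E_i[f;\mu_{1,i},\dots,\mu_{s,i}]\le C\|f\|_{U^k}^c$.
\end{lem}
\begin{proof}
Let $\bn_i$ be a list of $e\ge0$ measures, and let $\mu_i$ be one more. We first show that, with $j$ an independent copy of $i$,
\begin{equation}\label{double}
\bigl(\E_i[f;\bn_i,\mu_i]\bigr)^{2^{2e+1}}\le\E_{i,j}[f;\bn_i,\bn_j,\mu_i*\mu_j].
\end{equation}
Put
\[ \mathcal{F}_ig(x)=\E\prod_{\emptyset\ne J\subset\{1,\dots,e\}}g\Bigl(x+\sum_{r\in J}(h_r'-h_r)\Bigr), \]
the variables being sampled from $\bn_i$. Let $y$ and $y'$ be differences of two samples of $\mu_i$ and of $\mu_j$ respectively. Then
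\[ [f;\bn_i,\mu_i]=\E_xf(x)\,\E_yf(x+y)\,\mathcal{F}_i(\Delta_yf)(x). \]
By Cauchy--Schwarz in $x$, the square of the mean over $i$ is at most
\[ \E_{i,j}\E_{y,y'}\E_x\,f(x+y)f(x+y')\,\mathcal{F}_i(\Delta_yf)(x)\,\mathcal{F}_j(\Delta_{y'}f)(x). \]
For $e=0$ this is (\ref{double}). For $e>0$, translate $x$ by the sum of the $2e$ unprimed variables $h_r$ occurring in $\mathcal{F}_i$ and $\mathcal{F}_j$. Every factor in these two products is then independent of one of those variables. By (\ref{box}), the mean over $x$ is at most $[\Delta_{y'-y}f;\bn_i,\bn_j]^{1/2^{2e}}$, and H\"older's inequality gives (\ref{double}).

Now argue by induction on $s$. Note that $C\ge1$. Let $\delta$ be the quantity to be bounded, and put $\bn_i=(\mu_{r,i})_{r<s}$. Iterating (\ref{double}) gives
\[ \delta^{O(1)}\le\E_{i_1,\dots,i_T}[f;\bn_{i_1},\dots,\bn_{i_T},\mu],\qquad\mu=\mu_{s,i_1}*\dots*\mu_{s,i_T}. \]
For any $g$ we have
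\[ [g;\mu]=\sum_\chi|\widehat g(\chi)|^2|\widehat\mu(\chi)|^2\le[g;\mathbf u,\mathbf u]^{1/2}\Bigl(\sum_\chi|\widehat\mu(\chi)|^2\Bigr)^{1/2}, \]
and the last sum has mean at most $C$. Hence
\[ \delta^{O(1)}\le C\,\E[f;\bn_{i_1},\dots,\bn_{i_T},\mathbf u,\mathbf u]. \]
If $s>1$, apply the inductive hypothesis in the index $i_1$ to the derivatives of $f$ in all the other directions. By H\"older's inequality this replaces $\bn_{i_1}$ by a list of uniform measures, at the cost of a bounded power and a factor $C$. Do the same for $i_2,\dots,i_T$. We obtain $\delta\le C^{b}\|f\|_{U^k}^{c'}$ with $b\ge1$ and $0<c'\le1$, and the lemma follows since $\delta\le\delta^{1/b}$.
\end{proof}

We now set up the sum to be estimated. Identify $(m,n)$ with $z=m+in$. After multiplying by a positive $S$-unit, we may assume that $t_p\in\Z_p^2$ for all finite $p\in S$. Let $M$ be a large power of the product of these primes, and choose $z_0\in\Z[i]$ congruent to every $t_p$ modulo $M$. Let $\mathcal{B}$ be a small open box, with sides parallel to the axes, around a small positive multiple of $t_\infty$. Put
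\[ \gamma=\gcd(z_0,M),\qquad d_k=\pm\gcd(L_k(z_0),M)\quad(k\le4), \]
where the sign is that of $L_k$ on $\mathcal{B}$. For $z\equiv z_0\pmod M$, the numbers $z/\gamma$ and $L_k(z)/d_k$ are prime to $M$. Implied constants may depend on all these choices.

Let $I_k$ be the progression of integers in $L_k(N\mathcal{B})$ that are congruent to $L_k(z_0)$ modulo $M$. Define
\[ f_k(x)=1_{I_k}(x)\Lambda'(x/d_k),\qquad F(\zeta)=\prod_{k=1}^4f_k(L_k(\gamma\zeta))\quad(\zeta\in\Z[i]). \]
Define $f_k^\sharp$ and $F^\sharp$ in the same way from $\Lambda^\sharp$. The four conditions $L_k(\gamma\zeta)\in I_k$ say precisely that $\gamma\zeta\in N\mathcal{B}$ and $\gamma\zeta\equiv z_0\pmod M$.

\begin{lem}\label{bilinear}
Let $\varepsilon>0$, and let $\alpha,\beta$ be functions on $\Z[i]\setminus\{0\}$ bounded by the divisor function. Suppose that either $\beta=1$, or $\alpha$ is supported on $|a|\ge N^\varepsilon$. Then
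\[ \sum_{|a|\le N^{1/2-\varepsilon}}\ \sum_b\alpha(a)\beta(b)\,(F-F^\sharp)(ab)\ll_{\varepsilon,K}N^2(\log N)^{-K}. \]
\end{lem}
\begin{proof}
Take $G=\Z/N'\Z$, where $N'\asymp N$ is a prime exceeding a large multiple of $N$. Dilation preserves Gowers norms on $G$, and restriction to a progression costs a factor $O(\log N)$, by Fourier expansion. So (\ref{leng}) holds for $f_k-f_k^\sharp$ on $G$.

Write $L_k(\gamma\zeta)=\im(\lambda_k\zeta)$, where the $\lambda_k\in\Z[i]$ are pairwise independent over $\R$. By telescoping and rescaling, we may replace $F-F^\sharp$ by
\[ \Phi(\zeta)=\prod_{k=1}^4g_k(\im\lambda_k\zeta). \]
Here $g_k$ is supported on $I_k$ and $|g_k|\le1$, and one of the $g_k$, say $f$, has every Gowers norm $O((\log N)^{-K})$.

Restrict $a$ to a range $R\le|a|<2R$, so that $|b|\ll N/R$. Remove the coefficients by Cauchy--Schwarz. It then suffices to prove that $\E|Z|\ll(\log N)^{-K}$, where in the two cases
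\[ Z=\frac{R^2}{N^2}\sum_b\Phi(ab)\qquad\text{or}\qquad Z=\frac{R^2}{N^2}\sum_b\Phi(ab)\Phi(a'b), \]
and $a,a'$ are independent and uniform in that range.

The summand is a product of functions of linear forms $\im(\kappa_rb)$, $0\le r\le s$, with $s=3$ or $7$. Each $\kappa_r$ is some $\lambda_ka$ or $\lambda_ka'$, and we number them so that $\kappa_0$ is the multiple of $a$ that belongs to $f$. Put $H=\lfloor N/R^2\rfloor$. Replace $b$ by $b+\sum_{r\ge1}h_r\overline{\kappa_r}$, and average over $1\le h_r\le H$. We still have $|b|\ll N/R$. The $r$th factor does not depend on $h_r$, and the argument of $f$ becomes
\[ \im(\kappa_0b)+\sum_rq_rh_r,\qquad q_r=\im(\kappa_0\overline{\kappa_r}). \]
Let $g$ be the largest rational integer dividing $\kappa_0$. Each value of $\im(\kappa_0b)$ is taken $O(gN/R^2)$ times. So (\ref{box}) gives
\[ |Z|^{2^s}\ll g\,[f;\mu_1,\dots,\mu_s], \]
where $\mu_r$ is the law of $q_rh_r$. We have $\E g\ll\log N$. By H\"older's inequality, it remains to verify the hypothesis of Lemma \ref{concat} with $C=(\log N)^{O(1)}$.

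Either $q_r$ is a fixed non-zero multiple of $|a|^2$, or (in the second case only) it is the determinant of $\kappa_0$ and an independent vector $\kappa_r$, up to sign. There are $O(R^2/g^2)$ vectors $\kappa_0$ with a given $g$. For each of them, the equation $q_r=l$ requires $g\mid l$ and has $O(g)$ solutions $\kappa_r$. Hence, in all cases,
\[ \Pr(q_r=l)\ll\tau(l)/R^2\quad(l\ne0),\qquad\Pr(q_r=0)\ll N^{-\varepsilon}. \]
The variable $Y=q_r(h_r'-h_r)$ therefore satisfies
\[ |Y|\ll N,\qquad\eta:=\Pr(Y=0)\ll N^{-\varepsilon},\qquad\Pr(Y=l)\ll\tau(l)^2/N\quad(l\ne0). \]
Its characteristic function is $\phi=\E|\widehat\mu_r|^2$. For $T\ge\max\{2,1/\varepsilon\}$, Parseval's identity gives
\[ \sum_\chi\phi(\chi)^T\ll_T N\eta^T+\sum_\chi|\phi(\chi)-\eta|^2\ll1+\frac1N\sum_{0<l\ll N}\tau(l)^4\ll(\log N)^{15}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition \ref{primes}]
We show that
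\begin{equation}\label{goal}
\sum_\varpi F(\varpi)\gg N^2/\log N,
\end{equation}
the sum being over Gaussian primes. Those whose norm is not a rational prime contribute $O(N\log^4N)$. Any other $\varpi$ with $F(\varpi)>0$ gives the required point $z=\gamma\varpi$. The $P_k$ are distinct because no prime outside $S$ divides both coordinates of $z$.

Fix a small $\varepsilon>0$ and put $y=N^{1/2-2\varepsilon}$. List the Gaussian primes of absolute value at most $y$, up to units. The sum of $F-F^\sharp$ over the numbers free of these primes is
\[ \sum_\delta\mu(\delta)\sum_b(F-F^\sharp)(\delta b), \]
where $\delta$ runs through the squarefree products from the list and $\mu$ is the M\"obius function.

The terms with $|\delta|<N^\varepsilon$ are covered by the first case of Lemma \ref{bilinear}. In the others write $\delta=a\delta'$, where $a$ is the shortest initial product with $|a|\ge N^\varepsilon$. Then $|a|\le N^{1/2-\varepsilon}$. The only condition linking $a$ and $\delta'$ is that the last prime of $a$ precedes the first prime of $\delta'$. Fourier expansion of this inequality between indices separates the variables at the cost of a factor $O(\log N)$, and the second case of the lemma applies.

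A number in the support of $F$ that is free of the listed primes has at most two prime factors. Since $F^\sharp\ge0$, we obtain
\begin{equation}\label{sieve}
\sum_\varpi F(\varpi)\ge\sum_\varpi F^\sharp(\varpi)-\sum_{y<|\varpi_1|\le|\varpi_2|}F(\varpi_1\varpi_2)-O_\varepsilon\bigl(N^2(\log N)^{-2}\bigr).
\end{equation}

In the second sum on the right, fix $\varpi_1$, so that $y<|\varpi_1|\ll N^{1/2}$. For $p\le N^{1/100}$ outside $S$, none of $L_1,\dots,L_5$ vanishes modulo $p$ at $\gamma\varpi_1\varpi_2$. So $\varpi_2$ avoids $5+\leg{-1}{p}$ distinct lines in $\mathbb{F}_p^2$. Selberg's sieve \cite{FI} leaves $O(N^2|\varpi_1|^{-2}(\log N)^{-5})$ possibilities for $\varpi_2$. Now $F\ll\log^4N$, and $\sum|\varpi_1|^{-2}\ll\varepsilon$ for large $N$. So this sum is $O(\varepsilon N^2/\log N)$, with a constant independent of $\varepsilon$.

For the first sum we sift the primes $\varpi\in\gamma^{-1}N\mathcal{B}$ with $\varpi\equiv z_0/\gamma\pmod{M/\gamma}$, weighted by $\log|\varpi|^2$. For squarefree $d$ prime to $M$, the condition $d\mid L_1L_2L_3L_4(\gamma\varpi)$ selects a proportion
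\[ \rho(d)=\prod_{p\mid d}\frac{4}{p-\leg{-1}{p}} \]
of the reduced classes modulo $d$. Each factor is at most $1/2$, since $p\ge7$.

Apply (\ref{mitsui}) for $d\le Q^{C_0}$, where $C_0$ is a large constant. The last error term is negligible. By the Landau--Page theorem for $\Q(i)$ \cite[Theorem 1.9]{Wei}, at most one of the primitive characters involved has a zero $\beta>1-(\log N)^{-1/3}$. By Siegel's theorem, either $N^{2\beta-2}\ll(\log N)^{-K}$, or this character occurs only when $d$ is divisible by a fixed $d_0\gg(\log N)^{2K}$. Moreover
\[ \sum_{d\le Q^{C_0}}\rho(d)\ll\log N,\qquad\rho(d_0)\ll d_0^{-1/2}. \]
In both cases the remainders add up to $O(N^2(\log N)^{1-K})$.

By the fundamental lemma of the sieve \cite{FI}, a mass $\gg N^2(\log Q)^{-4}$ survives sifting by the primes below $Q$. On the surviving primes $F^\sharp\asymp(\log Q)^4$. Thus $\sum F^\sharp(\varpi)\gg N^2/\log N$, and (\ref{goal}) follows from (\ref{sieve}) when $\varepsilon$ is small enough.
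\end{proof}

\section{Some remarks on $ax^4+by^4+cz^4+dw^4=0$ and on longer forms}\label{sec5}

\begin{rem}
If $abcd$ is a square, the six singular fibres of either standard pencil on (\ref{general}) fall into pairs defined over $\Q(\sqrt{-ab})$, $\Q(\sqrt{-ac})$ and $\Q(\sqrt{-bc})$. The product of the three radicands is $-1$ modulo squares, so at most two pairs are rational. The surfaces with two rational pairs are exactly those of the shape (\ref{four}).

For the other surfaces our method would need simultaneous prime values of two or three irreducible binary quadratic forms, which we cannot supply. In particular we do not prove that $x^4-y^4=h(z^4-w^4)$, the equation of \cite[Section 5]{BU}, has a non-trivial solution for every $h$. The forms that arise there are $m$, $n$ and $m^2\pm hn^2$.
\end{rem}

\begin{rem}
Theorem \ref{thm8} is a sufficient condition for solubility, and not the full Hasse principle in eight variables. The congruences modulo $8$ make the rank in Lemma \ref{lemtwist} odd, and those modulo $5$ exclude (\ref{mod5}). We have not tried to find the weakest such conditions. Some restriction is inherent in the method: a form with only one negative coefficient has no linear section of the shape (\ref{four}), even over $\R$.
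\end{rem}

\end{document}
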